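\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title[Fillings of taut singularities]{On the symplectic fillings of taut weighted homogeneous singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
N\'emethi and Popescu-Pampu proved that every Stein filling of the link of a cyclic quotient singularity is diffeomorphic to a Milnor fiber, and asked which other surface singularities behave in this way. We prove the same statement, for all minimal strong symplectic fillings, for every normal surface singularity which is taut and weighted homogeneous. This class contains all rational singularities that are simple in the sense of Arnold. By examples of Beke, Plamenevskaya and Starkston, weighted homogeneity cannot be omitted. The proof does not enumerate the fillings. We find on the compactified filling a ruling whose fibers meet the curve at infinity in at most four points, and we make it holomorphic by applying Riemann's existence theorem to their cross-ratio.
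\end{abstract}

\maketitle

\section{Introduction}

\subsection{The question of N\'emethi and Popescu-Pampu}
The link of a normal surface singularity carries a canonical contact structure, which depends only on the resolution graph \cite{CNP}. The Milnor fibers of the singularity are Stein fillings of it. Lisca \cite{Li} classified the minimal symplectic fillings of the links of cyclic quotient singularities and conjectured that they are exactly the Milnor fibers. N\'emethi and Popescu-Pampu \cite{NP} proved this and raised the general problem:

\begin{question}\cite[(1.3)]{NP}\label{qu}
For which topological types is every Stein filling diffeomorphic to a Milnor fiber or to the minimal resolution?
\end{question}

They observed that rational double points and cyclic quotients, for which the answer is positive, are both rational and \emph{taut}, that is, determined analytically by their graphs. These two properties do not suffice. Beke, Plamenevskaya and Starkston \cite{BPS} found taut rational singularities whose links bound Stein rational homology balls that are not Milnor fibers. Their examples are not weighted homogeneous.

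The taut weighted homogeneous singularities form parts I--III of Laufer's list \cite{La}. They are rational, and their graphs are obtained from those of the rational double and triple points by lowering weights. Stevens \cite{St} conjectured that they are precisely the \emph{simple} normal surface singularities, those which deform to finitely many isomorphism classes only. He proved that every simple rational singularity is among them.

\subsection{The main results}
We answer (\ref{qu}) for this whole class.

\begin{theorem}\label{main}
Let $(X,0)$ be a taut weighted homogeneous normal surface singularity. Every minimal strong symplectic filling of its contact link is orientation-preserving diffeomorphic to a Milnor fiber of $(X,0)$.
\end{theorem}

We also obtain the following.

\medskip
$\bullet$ \emph{The same conclusion holds for many weighted homogeneous singularities with three legs which are not taut: all those of the types (a) and (b) of (\ref{ss:types}).}

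\smallskip
$\bullet$ \emph{The link of a rational triple point has a unique minimal filling up to diffeomorphism. The link of a simple rational singularity has finitely many.}

\smallskip
$\bullet$ \emph{A symplectic configuration which meets the fibers of a ruling in at most four points is diffeomorphic to a complex one, under a condition on the fibers with elliptic monodromy; see (\ref{realize}).}

\medskip
We do not decide whether different smoothing components always give different fillings, as was done in \cite{NP} for cyclic quotients.

\subsection{Earlier work}
A positive answer to (\ref{qu}) was known for simple elliptic singularities and rational double points (Ohta and Ono \cite{OO1,OO2}), and for all quotient singularities (Bhupal and Ono \cite{BO}; Park, Park, Shin and Urz\'ua \cite{PPSU}). Following Starkston \cite{Sta}, Choi and Park treated star-shaped graphs with a sufficiently negative central weight $-b$. They listed the fillings for three legs and $b\geq4$ \cite{CP1}, and related them to Milnor fibers for $n$ legs and $b\geq n+2$ \cite{CP2}. Eight of Laufer's nine families with three legs have $b=2$. As far as we know, their fillings were understood only for quotient singularities, apart from results on rational homology balls such as \cite{BS}. Negative answers to (\ref{qu}) are given in \cite{AO,PS,BNP,BPS}.

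Several of our tools are borrowed. We close up a filling with the curve at infinity $D$, as in \cite{Li,OO2,BO,BS}. We return to singularities by Pinkham's method \cite{P2}, as in \cite[\S 8]{SSW}. Riemann's existence theorem was applied to trigonal curves by Orevkov \cite{Or}; see also \cite{De}. Our lemma (\ref{hurwitz}) is an orbifold relative of a theorem of Edmonds \cite{Ed}. The importance of the class $2K+D$ is familiar from the theory of rational cuspidal curves \cite{Pa}.

\subsection{Organisation of the paper}
Sections \ref{s:wh} and \ref{s:J} are preparatory. In \S\ref{s:height} we construct the ruling, and in \S\ref{s:hol} we make it holomorphic. In \S\ref{s:smooth} we turn the resulting complex surface into a smoothing. The conclusions are drawn in \S\ref{s:concl}.

\subsection{Conventions and notations}
Fillings are strong symplectic fillings. A filling is minimal if it contains no symplectic $(-1)$-sphere; Stein fillings are minimal. Diffeomorphisms preserve orientations. A curve and its homology class have the same name, $K$ is the canonical class, and `snc' stands for simple normal crossings. A chain $(b_1,\dots,b_l)$ consists of spheres with self-intersections $-b_1,\dots,-b_l$. The legs of a star-shaped graph are read from the center.

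\section{Generalities on singularities with three legs}\label{s:wh}

\subsection{The graphs}\label{ss:types}
Consider a negative definite star-shaped graph of spheres, with central weight $-b$ and with three legs given by the Hirzebruch--Jung expansions of $n_i/q_i$. By \cite{P1}, the weighted homogeneous singularity with this graph is $X=\operatorname{Spec}R$, where
\[
R=\bigoplus_{k\geq0}H^0\big(\PP^1,\cO(\lfloor k\Lambda\rfloor)\big),\qquad
\Lambda=b\,p_0-\sum_{i=1}^3\frac{q_i}{n_i}\,p_i .
\]
It is rational if and only if
\begin{equation}\label{rat}
H^1\big(\PP^1,\cO(\lfloor k\Lambda\rfloor)\big)=0\quad\text{for all }k\geq0 .
\end{equation}
We shall treat the following four types, where $b',b''\geq2$ are arbitrary.
\begin{itemize}
\item[(a)] $b\geq3$.
\item[(b)] $b=2$, $q_1/n_1\leq1/2$ and $q_2/n_2\leq1/2$.
\item[(c)] $b=2$, the first leg is $(n_1)$ with $n_1\geq3$, and the second is $(2,b')$.
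\item[(d)] $b=2$, the first leg is $(2)$, the second is $(2,b')$, and either $1/2<q_3/n_3\leq3/4$ or the third leg is $(2,2,2,b'')$.
\end{itemize}
Laufer's list of taut weighted homogeneous singularities is reproduced in \cite[Table 1]{St}. It consists of the cyclic quotients and of nine families III.1--III.9. The family III.1 is type (a), the families III.2 and III.3 are of type (b), the family III.4 is of type (c), and III.5--III.9 make up type (d). All four types are rational; for (a), (b) and (c) this is immediate from (\ref{rat}).

\begin{lemma}\label{ineq}
For the types (c) and (d) one has $\sum_{i=1}^3\lceil (kq_i-1)/n_i\rceil\leq2k$ for all $k\geq1$.
\end{lemma}

\begin{proof}
We have $q_2/n_2=b'/(2b'-1)$. The second term equals $1$ for $k=1$ and does not increase with $b'$ for $k\geq2$. So it is at most $\lceil(2k-1)/3\rceil\leq(2k+1)/3$. For type (c) the sum is therefore at most $(k+1)/3+(2k+1)/3+k<2k+1$.

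For type (d) the third term is at most $\lceil(4k-1)/5\rceil$. Indeed, this bound equals $k$ for $k\leq3$. For $k\geq4$, both $3k/4$ and $(k(3b''-2)-1)/(4b''-3)$ are at most $(4k-1)/5$. Hence the sum is at most $k/2+(2k+1)/3+(4k+3)/5<2k+1$.
\end{proof}

\subsection{Closing a filling}\label{ss:cap}
Compactify $X$ to $\operatorname{Proj}R[t]$ and resolve the three singular points at infinity. The curve at infinity $D$ is an snc tree of spheres. It has a center $A$ with $A^2=b-3$, and three legs given by $n_i/(n_i-q_i)$, see \cite{P2,SSW}. We denote its graph by $\Gamma^*$.

Choose a very ample divisor supported on $D$ and a homogeneous basis $1,f_1,\dots,f_N$ of its sections. On $X$, the Fubini--Study form has the potential $\varphi=\log(1+\sum|f_i|^2)$. The positive levels of $\varphi$ are regular, and the small ones represent the contact link \cite{CNP}. The exterior of such a level is a regular neighborhood of $D$ with concave boundary. We call it \emph{the cap}.

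Let $W$ be a minimal filling. We rescale it and add a trivial collar, which affects neither its diffeomorphism type nor its minimality, and glue it to the cap. We obtain a closed symplectic manifold
\[
Z=W\cup\text{cap}\ \supset\ D .
\]
It has tame almost complex structures $J$ which agree with the complex structure of the cap.

\subsection{The class $2K+D$}
When we blow up a double point of $D$, we always include the exceptional curve in $D$. Thus $D$ remains a tree with three ends.

\begin{lemma}\label{noneff}
Suppose that $X$ is of type (c) or (d). Then one cannot write $2K+D=\sum a_jD_j+M$, where the $D_j$ are the components of $D$, the $a_j$ are non-negative integers and $M\cdot D_j\geq0$ for all $j$. This remains true after blowing up double points of $D$.
\end{lemma}

\begin{proof}
Such a decomposition can be pushed forward, so we may assume that the graph is $\Gamma^*$. Write $M=2(K+D)-\sum(a_j+1)D_j$, and let $k\geq1$ be the coefficient of $A$ in the last sum. The class $K+D$ has degree $1$ on $A$, degree $-1$ on the three ends, and degree $0$ on the other components.

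Let $(d_1,\dots,d_l)$ be the leg given by $n/(n-q)$. Let $c_1,\dots,c_l$ be the coefficients $a_j+1$ along it, and put $c_0=k$, $c_{l+1}=0$. Then $d_jc_j-c_{j-1}-c_{j+1}$ is at least $0$ for $j<l$ and at least $2$ for $j=l$. Multiply these inequalities by the determinants of the chains $(d_{j+1},\dots,d_l)$ and add them. This gives $nc_1-(n-q)k\geq2$, that is,
\[
c_1\geq k+1-\lceil(kq-1)/n\rceil .
\]
Since $A^2=-1$, we get $M\cdot A\leq\sum_i\lceil(kq_i-1)/n_i\rceil-2k-1$. This is negative by (\ref{ineq}).
\end{proof}

\section{Generalities on pseudoholomorphic curves}\label{s:J}

In this section $(Z,J)$ is any closed almost complex $4$-manifold tamed by a symplectic form. Curves are $J$-holomorphic. We use freely positivity of intersections, the adjunction formula and, when $b^+=1$, the Hodge index inequality.

\subsection{Local integrability}
Let $\cC$ be a finite union of curves and points near which $J$ is integrable. A \emph{modification} of $J$ is a deformation through tame structures which is constant near $\cC$.

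\begin{lemma}\label{local}
Let $\cC'$ be a finite union of embedded spheres which, outside $\cC$, meet each other only in transverse double points. After a modification, $\cC'$ is still holomorphic and $J$ is integrable near $\cC\cup\cC'$.
\end{lemma}

\begin{proof}
At a double point outside $\cC$, take coordinates in which the two branches are the axes, holomorphically parametrized. On a small ball, deform $J$ to the standard structure, keeping the axes holomorphic. Now identify a neighborhood of each new sphere with a neighborhood of the zero section of a holomorphic line bundle. Choose the identification complex linear along the sphere, and holomorphic near the finitely many points where it meets $\cC$ or another sphere. We get an integrable structure near $\cC'$ which equals $J$ along $\cC'$ and near $\cC$. Interpolate between the two structures in a thin neighborhood. All these changes are $C^0$-small, so they preserve tameness.
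\end{proof}

Points of $\cC$ can be blown up holomorphically, and $(-1)$-spheres in $\cC$ can be contracted. The result is again tame. Indeed, a logarithmic cut-off makes a taming form K\"ahler near the point or the sphere, and then the usual K\"ahler constructions apply.

In what follows, $\cC$ always contains $D$ or its image, the spheres already treated by (\ref{local}), and the images of the contracted curves. Thus a modification made after a contraction lifts to $Z$. None of this changes the smooth pair $(Z,D)$ or the class $K$.

\subsection{Rulings}

\begin{lemma}\label{ruling}
Let $F$ be the class of an embedded holomorphic sphere of square $0$. After a modification, the holomorphic cycles of class $F$ are the fibers of a smooth map $\pi$ onto a surface, and the following hold.
\begin{itemize}
\item[(i)] $J$ is integrable and $\pi$ is holomorphic near the reducible fibers, and $Z$ is obtained from a sphere bundle by holomorphic blow-ups.
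\item[(ii)] Every component of a reducible fiber which is not in $\cC$ is a $(-1)$-sphere. If $\cC$ is an snc curve, so is its union with the reducible fibers.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite{Mc}, $b^+(Z)=1$. By (\ref{local}) we may keep $J$ fixed near the given sphere. The components of a reducible cycle of class $F$ are orthogonal to $F$. None of them is a proper fraction of $F$, because $K\cdot F=-2$ and $K$ is characteristic. So they have negative squares. The irreducible curves of negative square orthogonal to $F$ give non-zero vectors with non-negative mutual products in the negative definite lattice $F^\perp/F$. Hence there are at most $2b_2(Z)$ of them.

Choose a closed neighborhood of $\cC$ containing none of these curves except those in $\cC$, and perturb $J$ generically outside it. Now every component not in $\cC$ is regular, so it is a $(-1)$-sphere. Two such components are disjoint, unless they meet once and form a whole fiber. Small generic translations near their intersections with $\cC$ put them in general position with respect to $\cC$, and they remain holomorphic after a small modification. Apply (\ref{local}) to them. If new reducible cycles have appeared, repeat the procedure; it stops by the above bound.

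As on a complex surface, each reducible cycle now contracts to a smooth sphere of square $0$. After these contractions no reducible cycle is left, and the spheres of class $F$ are the fibers of a sphere bundle \cite{Mc}.
\end{proof}

We call $F$ a \emph{ruling}, and $h=D\cdot F$ its \emph{height}. A configuration in $\cC$ which contracts to a sphere of square $0$ defines a ruling, since that sphere moves. The curve $D$ of (\ref{ss:cap}) supports a class of positive square, so it has a horizontal component. Consequently the base of any ruling of our $Z$ is a sphere.

\subsection{Rational manifolds}\label{ss:rat}
Suppose that $Z$ is a rational symplectic manifold. We use two facts, valid for every tame $J$.

\smallskip
(E) \emph{If $L^2-K\cdot L\geq0$, then $L$ or $K-L$ is effective}, that is, a non-negative integral combination of curves. This follows from Taubes' theorem and the wall crossing formula; see \cite[\S2]{Zh}.

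\smallskip
(R) \emph{If $b_2(Z)\geq2$, then $Z$ has a ruling after a modification.} By Zhang's cone theorem \cite[Theorem 1.1]{Zh}, either $Z$ contains a holomorphic $(-1)$-sphere, or it has a ruling, or it is $\C\PP^2$. Contract $(-1)$-spheres until one of the last two cases occurs. In the case of $\C\PP^2$, take the pencil of lines through the image of the last contracted sphere.

\section{Rulings of small height}\label{s:height}

We return to the pair $(Z,D)$ of (\ref{ss:cap}).

\subsection{The statement, and the types (a) and (b)}

\begin{proposition}\label{height}
If $X$ is of one of the types (a)--(d), then, after blowing up double points of $D$ and modifying $J$, there is a ruling of height $2\leq h\leq4$.
\end{proposition}

The proof occupies this section. We write $C$ for the first curve of the third leg of $D$.

For type (a), blow up $b-3$ times a double point of $D$ lying on $A$. Then $A$ is a ruling of height $3$.

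For type (b), the first two legs of $D$ begin with $(-2)$-curves. Together with $A$ they form a fiber $(2,1,2)$. The horizontal part of $D$ consists of the bisection $C$ and of at most two sections.

\subsection{Reducing height five}\label{ss:five}
Let $F$ be a ruling of height $5$. Suppose that $D$ contains a section $T$ with $T^2=-2$, which meets $\beta$ other components of $D$. In each fiber, contract the components that do not meet $T$. We obtain a sphere bundle, whose blown up points we call \emph{centers}. For a center $u$, let $E_u$ be the class of the total exceptional divisor of its first blow-up, and put $m_u=D\cdot E_u$. Then $m_u$ is the multiplicity at $u$ of the image of $D$, diminished by $1$ if the first exceptional curve over $u$ belongs to $D$.

If $u$ and $v$ are centers on different fibers, then
\[
F'=(F-E_u)+T+(F-E_v)
\]
is the total transform of a chain $(1,2,1)$. So it is a ruling. Since $D\cdot T=\beta-2$, its height is
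\begin{equation}\label{newheight}
D\cdot F'=8+\beta-m_u-m_v .
\end{equation}

\begin{lemma}\label{triple}
Suppose that $D$ contains a second section. Let $V\subset D$ be a vertical $(-2)$-curve which meets $T$, no other horizontal component, and at most one other component of $D$. Then its fiber carries a center $v$ with $m_v\geq3$.
\end{lemma}

\begin{proof}
Exactly two blow-ups take place on $V$. If they are at two different centers $v,v'$, then $m_v+m_{v'}=D\cdot(F-V)\geq5$, and we are done. Otherwise they are at a center $v$ and at a point $v'$ infinitely near to it. Let $\mu,\mu'$ be the multiplicities at $v,v'$ of the union of the horizontal components other than $T$. Then $\mu+\mu'=4$. The second section passes through $v$ but not through $v'$, so $\mu>\mu'$. Hence $\mu\geq3$. As the image of $V$ also contains $v$, we get $m_v\geq3$.
\end{proof}

\subsection{Type (c)}
The first leg of $D$ is a chain of $n_1-1$ curves $G_1,G_2,T,V,\dots$ of square $-2$. The second consists of a $(-3)$-curve $G_3$ followed by $b'-2$ curves $S,\dots$ of square $-2$. The cycle
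\[
F=G_2+2G_1+3A+G_3
\]
is a ruling. The horizontal components are the trisection $C$ and, when they exist, the sections $T$ and $S$. We are done unless both exist.

In that case apply (\ref{ss:five}). The displayed fiber has a center $u$ with $E_u=G_1+2A+G_3$. One finds $m_u=3$ and $C\cdot E_u=2$.

If $\beta=2$, then (\ref{triple}) gives a center $v$ with $m_v\geq3$ on the fiber of $V$.

If $\beta=1$, consider the images of $S$ and $C$ in the bundle. They are disjoint from $T$, so their classes are $T+2F$ and $3(T+2F)$. Hence four blow-ups take place on $S$, and the multiplicities of $C$ at them add up to $6$. One of them is at $u$. The other three lie over other fibers, because $S$ meets $G_3$, the first exceptional curve over $u$. At one of these three, $C$ has multiplicity at least $2$. So there is a center $v\neq u$ on $S$ at which $C$ is singular, and $m_v\geq2$.

In both cases (\ref{newheight}) is at most $4$. It is at least $2$, since $G_3\cdot F'=1$ and $C\cdot F'\geq6-2-3$.

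\subsection{Type (d)}
The first leg of $D$ is a single $(-2)$-curve $G$. The second consists of a $(-3)$-curve $G_3$ followed by $b'-2$ curves $S,T,V,\dots$ of square $-2$. The third begins with $C^2=d-6$, where $d\in\{1,2,3\}$. If $d=1$, its remaining curves have square $-2$.

Contract $A$, $G$ and $G_3$, and call the result $Z_1$. The image $Q$ of $C$ is a rational curve with one ordinary cusp, and $Q^2=-K\cdot Q=d$. By the main theorem of \cite{OO3}, a closed symplectic manifold containing such a curve of positive square is rational. Contract $(-1)$-spheres disjoint from $Q$ as long as there are any, and call the result $Z'$.

On $Z'$ we have $K=-Q$. Indeed, $K+Q$ is effective by (E). It is orthogonal to $Q$, so its components are disjoint from $Q$ and have negative squares. If $K+Q\neq0$, then $(K+Q)^2<0$. Some component then has negative canonical degree and is a $(-1)$-sphere, which is excluded.

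It follows that every irreducible curve of $Z'$ disjoint from $Q$ is a $(-2)$-sphere. Hence a $(-2)$-curve of $Z_1$ disjoint from $Q$ is either contracted or has a neighborhood on which $Z_1\to Z'$ is an isomorphism. Therefore:
\begin{equation}\label{chain}
\begin{array}{c}
\text{a chain of $(-2)$-curves of $Z_1$ disjoint from $Q$ is either}\\
\text{entirely contracted or untouched by $Z_1\to Z'$.}
\end{array}
\end{equation}

Let $\Theta\subset Z'$ be the image of the third leg without $C$. If it is not empty, it is a connected reduced curve with $Q\cdot\Theta=1$. We claim that then \emph{$\Theta^2=-1$ and $\Theta$ is an snc tree of spheres}. By adjunction, $\Theta^2=2p_a(\Theta)-1$. If $d\geq2$, the index inequality gives $\Theta^2\leq1/d$, so $p_a(\Theta)=0$, which proves the claim. If $d=1$, the canonical degree of the first curve of $\Theta$ is $0$ on $Z_1$ and $-1$ on $Z'$. So this curve is blown up exactly once, at a smooth point. By (\ref{chain}), $\Theta$ is a chain $(1,2,\dots,2)$.

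\medskip
$\bullet$ \emph{The case $b'=2$.} A ruling $F$ of $Z'$ has height $2+\Theta\cdot F$. If $\Theta$ is empty, apply (R). If $d\geq2$, then $Q-\Theta$ is effective by (E), because
\[
(Q-\Theta)^2-K\cdot(Q-\Theta)=2d-4\geq0,\qquad (K-Q+\Theta)\cdot Q<0 .
\]
So $\Theta\cdot F\leq Q\cdot F=2$ for the ruling given by (R). If $d=1$, contract $\Theta$. Take a ruling of the resulting manifold or, if this is $\C\PP^2$, the pencil of lines through the image of $\Theta$. Then $\Theta\cdot F\leq1$.

\medskip
$\bullet$ \emph{The case $b'\geq3$.} On $Z_1$ we have $S^2=K\cdot S=-1$ and $Q\cdot S=2$. On $Z'$ the canonical degree of $S$ is $-2$. So $S$ is blown up exactly once, at a smooth point $u\notin Q$, and its image in $Z'$ is a ruling $F$. The curve $\Theta$ can meet this fiber only at $u$, and $\Theta\cdot F=\operatorname{mult}_u\Theta\leq2$. By (\ref{chain}), the chain $T,V,\dots$ contributes $1$ to the height if it is present in $Z'$, and $0$ otherwise. Since $Q\cdot F=2$, we are done unless $T$ is present in $Z'$ and $u$ is a double point of $\Theta$.

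In that case the two components $R_1,R_2$ of $\Theta$ through $u$ are sections, and we apply (\ref{ss:five}). The contraction to the bundle factors through $Z'$, and $u$ is a center. The first exceptional curve over $u$ meets $S$, whose only neighbors in $D$ are $G_3$ and $T$. So this curve is not in $D$, and $m_u=3$.

If $\beta=2$, then (\ref{triple}) gives a center $v$ with $m_v\geq3$ on the fiber of $V$.

If $\beta=1$, note that the images of $R_1$ and $R_2$ in the bundle have class $T+2F$, so their intersection number is $2$. In $Z'$ they meet only at $u$, transversally. Hence they pass through a common center $v$ of the map from $Z'$ to the bundle, on another fiber. The image of $Q$ passes through $v$ too, since $Q\cdot E_v=-K\cdot E_v=1$. So $m_v\geq2$.

In both cases (\ref{newheight}) is at most $4$, and it is at least $C\cdot F'\geq4-0-2$. This ends the proof of (\ref{height}). \qed

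\section{`From symplectic rulings to complex ones'}\label{s:hol}

\subsection{Marked rulings}\label{ss:marked}

\begin{definition}
A \emph{marked ruling} of degree $h$ consists of a smooth map $\pi:Z\to S^2$ from a closed oriented $4$-manifold, a subset $H\subset Z$ and a finite set $\Sigma\subset S^2$, with two properties. Over $S^2\setminus\Sigma$, the pair $(Z,H)$ is a smooth bundle of spheres with $h$ marked points. Over a disc around each point of $\Sigma$, complex structures compatible with the orientations are given, for which $\pi$ is holomorphic and $H$ is a complex curve without vertical components.

Blowing up points of $H$ and points infinitely near to them, we can make $H\cup\pi^{-1}(\Sigma)$ snc. The marked ruling is \emph{algebraic} if the pair so obtained is diffeomorphic to a pair formed by a smooth projective rational surface and a curve on it.
\end{definition}

The ruling of (\ref{height}) gives a marked ruling as follows. Blow up the intersection points of the horizontal components of $D$, let $H$ be the union of these components, and apply (\ref{ruling}) with $\cC=D$. At a point where $H$ is tangent to an irreducible fiber, it is the graph of a function on that fiber. By the similarity principle, the leading Taylor term of this function is $y^k$ in suitable coordinates. A small isotopy of $H$ replaces such a point by $k-1$ tangencies modeled on $t=y^2$, and we may put all tangencies on different fibers. These fibers then have holomorphic neighborhoods. Let $\Sigma$ consist of their images and of the images of the reducible fibers and of the fibers contained in $D$.

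Suppose that $h=4$. The Teichm\"uller space of the sphere with four marked points is the upper half-plane $\HH$, and the mapping class group acts on it through $PSL_2(\Z)$. Let $j:\HH\to\C$ be the quotient map, ramified to order $3$ over $0$ and to order $2$ over $1$. We have a monodromy representation
\[
\rho:\pi_1(S^2\setminus\Sigma)\longrightarrow PSL_2(\Z).
\]
Near $x\in\Sigma$, the given complex structure defines a holomorphic equivariant \emph{period map} to $\HH$, whose composition with $j$ is meromorphic at $x$. We call $x$ \emph{parabolic} if this function has a pole. Otherwise the local monodromy is either trivial or a rotation by $2\pi r/m$, with $(m,r)$ equal to $(2,1)$, $(3,1)$ or $(3,2)$. In the latter case we call $x$ \emph{elliptic of type} $(m,r)$.

\subsection{Changing the local period map}

\begin{lemma}\label{change}
Let $Y\to\Delta$ be a holomorphic marked ruling of degree $4$ over a disc, with $H\cup\pi^{-1}(0)$ snc and with period map $\tau_0$. Let $\tau_1$ be another holomorphic map to $\HH$, equivariant for the same monodromy. After shrinking $\Delta$, the marked bundle over $\Delta\setminus0$ defined by $\tau_1$ has an snc completion $Y_1$ with the following property. There is a diffeomorphism $Y\to Y_1$ which respects the curves $H\cup\pi^{-1}(0)$ and agrees near the boundary with the natural identification of the two smooth marked bundles.
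\end{lemma}

The natural identification exists, and is unique up to isotopy, because the components of the diffeomorphism group of a sphere with at least three marked points are contractible.

\begin{proof}
Use a disc or half-plane model of $\HH$ in which the monodromy is a rotation or a translation, and put $\tau_s=(1-s)\tau_0+s\tau_1$. After shrinking $\Delta$, this is an equivariant holomorphic map to $\HH$ for all $s$ in a complex neighborhood of $[0,1]$. It defines a holomorphic bundle of marked lines over $\Delta\setminus0$.

After a base change $t=w^m$, the marked points become $0,1,\infty,\lambda_s(w)$. For a suitable ordering, either $\lambda_s(0)\notin\{0,1,\infty\}$ for all $s$, or $\lambda_s$ is $w^\nu$ times a unit, with $\nu>0$ independent of $s$. In the first case take the product of the $w$-disc and $\PP^1$. In the second, blow up this product $\nu$ times to separate the sections $0$ and $\lambda_s$. These are the minimal semistable models, so $\Z/m\Z$ acts on them. They form a smooth family of snc pairs. The action is locally linearizable, hence locally independent of $s$. Taking quotients and resolving them simultaneously, we obtain a smooth family of snc completions $Y_s$.

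The surfaces $Y_0$ and $Y$ are related by blow-ups and blow-downs of snc pairs. These can be carried out in the whole family, so we may assume that $Y_0=Y$. Ehresmann's theorem for snc pairs, relative to the boundary, finishes the proof.
\end{proof}

\subsection{Realizing the monodromy}

\begin{lemma}\label{hurwitz}
Suppose that $h=4$, that at most two points of $\Sigma$ are elliptic, and that at most one is of type $(3,2)$. Then, for some complex structure on $S^2$, there is a holomorphic $\rho$-equivariant map from the universal cover of $S^2\setminus\Sigma$ to $\HH$.
\end{lemma}

\begin{proof}
We may forget the points with trivial local monodromy. If no point is parabolic, the image of $\rho$ is finite cyclic, and the constant map to a fixed point will do. So assume that there are parabolic points.

Since $\HH$ is contractible, there is a smooth equivariant map $\tau$ such that $g=j\circ\tau:S^2\to\PP^1$ is the given meromorphic function near the parabolic points and has the form $\mathrm{const}+t^r$ near the elliptic ones. We may assume that $g$ is transverse to the line $\ell=\{\operatorname{Re}j=1/2\}$. The closure $G$ of $g^{-1}(\ell)$ is a graph, possibly with some circles as additional components. Its vertices are the parabolic points, and they have even valency.

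A component $\Omega$ of $S^2\setminus G$ is mapped into one of the two half-planes bounded by $\ell$. This half-plane contains exactly one branch value of $j$, of order $m\in\{2,3\}$. Identify it with the unit disc by a coordinate $z$ sending the branch value to $0$ and $\infty$ to $1$. On each component of its preimage in $\HH$, the map $j$ reads $z=w^m$. Thus on $\Omega$ the map $\tau$ is an $m$-th root $w$ of $z\circ g$. The line $\ell$ lifts to the $m$ arcs into which the $m$-th roots of unity cut the circle $|w|=1$. At a \emph{corner} of $\Omega$, where $\partial\Omega$ passes through a vertex, $w$ moves from one arc to the next.

\smallskip
\emph{Step 1: we may assume that $G$ is connected.} If it is not, some region $\Omega$ has two boundary components, at least one of which has a corner. Join them by an embedded arc $\gamma\subset\Omega$ avoiding the elliptic points. Prolong $\gamma$ alongside the component with corners, past a suitable number of corners, until both ends of $w(\gamma)$ lie on the same one of the $m$ arcs. We can then deform $\tau$ near $\gamma$ so as to push $\gamma$ across that arc. This replaces $G$ by its band sum along $\gamma$. The two ends of $\gamma$ lie on different components of $G$, and a graph with even valencies has no separating edge. So the number of components drops by one.

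\smallskip
\emph{Step 2: construction of a branched covering.} Now every region is a disc. Orient the edges as the boundary of the preimage of one half-plane. Since $g$ is holomorphic near the vertices, each edge runs from the initial end of $\ell$ to its final end. After a homotopy, each edge is therefore mapped homeomorphically onto $\ell$. If $\Omega$ has $\kappa\geq1$ corners, then $z\circ g:\partial\Omega\to S^1$ is a covering of degree $\kappa$.

The monodromy of $w$ along $\partial\Omega$ shows that $\kappa\equiv\sum r_x \pmod m$, where $x$ runs over the elliptic points of $\Omega$. Our hypotheses give $\sum r_x\leq m$. Hence, if $\Omega$ contains elliptic points, we can write $\kappa=\sum\kappa_x$ with $\kappa_x>0$ and $\kappa_x\equiv r_x\pmod m$. If it contains none, then $m$ divides $\kappa$; we choose any $x\in\Omega$ and put $\kappa_x=\kappa$.

Replace $z\circ g$ on $\Omega$ by a branched covering of the disc with the same boundary values, whose zeros are the points $x$, with local degrees $\kappa_x$. A Blaschke product composed with a homeomorphism provides one. Its $m$-th root has the same monodromy as $w$, and we choose the root which equals $w$ on $\partial\Omega$.

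The new $\tau$ is again equivariant, and the new $g$ is a branched covering of $\PP^1$. Pull back the complex structure by $g$.
\end{proof}

\begin{theorem}\label{realize}
A marked ruling of degree $3$ is algebraic. So is a marked ruling of degree $4$ which satisfies the hypotheses of (\ref{hurwitz}).
\end{theorem}

\begin{proof}
Make $H\cup\pi^{-1}(\Sigma)$ snc. If $h=4$, take the complex structure on $S^2$ and the map $\tau$ given by (\ref{hurwitz}). After an isotopy relative to $\Sigma$, this complex structure is smooth and agrees with the given ones near $\Sigma$. Pull back the universal marked line by $\tau$ and divide by the monodromy. We get a holomorphic marked bundle over $S^2\setminus\Sigma$, smoothly isomorphic to ours. By (\ref{change}), it can be completed over each point of $\Sigma$ so that this isomorphism, restricted to the complement of small discs, extends to a diffeomorphism of pairs. The completed surface is ruled over $\PP^1$, hence projective and rational.

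If $h=3$, the Teichm\"uller space is a point. The holomorphic marked bundle with the given monodromy then glues directly to the given local pieces.
\end{proof}

\subsection{Counting the elliptic fibers}

\begin{proposition}\label{count}
If the marked ruling obtained from (\ref{height}) has degree $4$, it satisfies the hypotheses of (\ref{hurwitz}).
\end{proposition}

\begin{proof}
The fiber over an elliptic point is reducible, so its union with $H$ is snc. By (\ref{change}) we may assume that the period map is constant near each elliptic point. After a base change the marked points are then constant, and they are permuted by a rotation of $\PP^1$ which acts non-trivially on $\HH$. This rotation has order $3$, or order $4$, or order $2$ with both fixed points marked. So the germ is bimeromorphic to $\Delta\times\PP^1$ with $H=\{f=0\}$, for one of the four polynomials below. A cubic $f$ is regarded as a quartic with the additional root $y=\infty$.
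\[
\begin{array}{c|c|c|c|c}
f & \text{type} & d & \text{fiber} & \text{poles}\\ \hline
y^3-t & (3,1) & 2 & (3,1,2,2) & \text{first curve}\\
y^4-t & (2,1) & 3 & (4,1,2,2,2) & \text{first curve}\\
y(y^2-t) & (2,1) & 3 & (2,1,2) & \text{all curves}\\
y^3-t^2 & (3,2) & 4 & (2,2,1,3) & \text{all curves}
\end{array}
\]
Here $d$ is the order of the discriminant. The fiber shown is that of the minimal embedded resolution of $tf=0$, beginning with the strict transform of $t=0$. The ramified branch of $H$ meets the $(-1)$-curve. The section $y=\infty$ meets the first curve, and in the third row the section $y=0$ meets the last one. The last column lists the fiber components along which $(dt\wedge dy)^{\otimes2}/(tf)$ has a pole. These poles are simple, so further blow-ups create no new ones. The $(-1)$-curve meets three other branches, hence every snc model dominates this one. In particular $Z$ does.

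For type (b), $H$ consists of two sections and the sphere $C$. Only the third row is possible, and it gives a branch point of the double covering $C\to S^2$. There are only two such points, and we are done. For type (a) the degree is $3$. From now on let $X$ be of type (c) or (d).

\smallskip
\emph{A formula for $2K+D$.} For every $x\in\Sigma$ we choose a bimeromorphic model $\Delta\times\PP^1$ in which $H=\{f_x=0\}$ has no point of multiplicity greater than $2$. At the elliptic points we take the models of the table. At the other points we take a model in which the order $d_x$ of the discriminant is minimal. This works because, at a point of multiplicity at least $3$, the substitution $t^{-3}f(t,ty)$ would lower that order.

The form $\eta_x=(dt\wedge dy)^{\otimes2}/f_x$ has divisor $-H$ on the model. By the bound on multiplicities, its divisor on $Z$ is $-H+V_x$, where $V_x\geq0$ is supported on the fiber over $x$.

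Glue these models in place of the corresponding parts of $Z$. We obtain a sphere bundle, on which $K_{\rm rel}=K+2F$ has square $0$. The class $2K_{\rm rel}+H$ has degree $0$ on $F$, so it equals $aF$ for an integer $a$. Smooth $H$ holomorphically near the special fibers. The adjunction and Riemann--Hurwitz formulae then give $\sum d_x=H\cdot(H+K_{\rm rel})=6a$. Passing to $Z$ through a common blow-up, we obtain
\begin{equation}\label{formula}
2K+D=(a-4)F+\sum_{x\in\Sigma}(V_x+D_x),\qquad 6a=\sum_{x\in\Sigma}d_x,
\end{equation}
where $D_x$ is the part of $D$ contained in the fiber over $x$.

Call $x$ \emph{full} if the divisor $V_x+D_x$ contains the whole fiber, with its multiplicities. For an elliptic point this means that all vertical poles of $\eta_x/t$ belong to $D$. Put $e_x=d_x+6$ if $x$ is full, and $e_x=d_x$ otherwise. If $\sum e_x\geq24$, then (\ref{formula}) expresses $2K+D$ as a non-negative integral combination of fibers and fiber components. This contradicts (\ref{noneff}). Since the sum is divisible by $6$,
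\begin{equation}\label{18}
\sum_{x\in\Sigma}e_x\leq18 .
\end{equation}

\smallskip
\emph{The contribution of an elliptic point.} By (\ref{ruling})(ii), every fiber component of square at most $-2$ belongs to $D$. So the points of the first two rows are full. A point of the last two rows is full unless the $(-1)$-curve $E$ of the table is not in $D$.

In the fourth row this cannot happen. The part of the fiber beyond $E$, on the side of the $(-3)$-curve, contains a component of $D$ and does not meet $H$. So $D$ would be disconnected.

Suppose that it happens in the third row. On each side of $E$, the fiber contains a component of $D$ and meets $H$ exactly once. So each side contains an end of the tree $D$. As $D$ has only three ends, this occurs for at most one $x$.

Thus $e_x\geq8$ for every elliptic point, with at most one exception, for which $e_x=3$. Moreover $e_x=10$ for the type $(3,2)$. Three elliptic points would contribute at least $19$, and two points of type $(3,2)$ would contribute $20$. Both possibilities contradict (\ref{18}).
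\end{proof}

\section{`From fillings to smoothings'}\label{s:smooth}

\subsection{Deformations of negative weight, following Pinkham}

\begin{proposition}\label{pinkham}
Let $X$ be a rational singularity as in (\ref{ss:types}). Let $Z_0$ be a smooth projective rational surface containing an snc tree of spheres $D_0$ with graph $\Gamma^*$. Suppose that no $(-1)$-curve is disjoint from $D_0$. Then the complement of a regular neighborhood of $D_0$ is diffeomorphic to a Milnor fiber of $X$.
\end{proposition}

\begin{proof}
Contract the three legs of $D_0$. We get a normal surface $\bar Z$ with three cyclic quotient points on the central curve $A\simeq\PP^1$, near which $(\bar Z,A)$ is a toric pair. The normal $\Q$-divisor of $A$ is determined by $\Gamma^*$, up to linear equivalence and an automorphism of $\PP^1$. So it is the divisor $\Lambda$ of (\ref{ss:types}). We have exact sequences, compatible with products,
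\[
0\to\cO_{\bar Z}((k-1)A)\to\cO_{\bar Z}(kA)\to\cO_{\PP^1}(\lfloor k\Lambda\rfloor)\to0 .
\]
Since $H^1(\cO_{\bar Z})=0$, induction and (\ref{rat}) give $H^1(\cO_{\bar Z}(kA))=0$ for all $k\geq0$.

Let $\widetilde R=\bigoplus_{k\geq0}H^0(\cO_{\bar Z}(kA))$, and let $t\in\widetilde R_1$ be the equation of $A$. The vanishing shows that $\widetilde R/t\widetilde R=R$. Hence $\widetilde R$ is finitely generated, and $t:\operatorname{Spec}\widetilde R\to\C$ is a $\C^*$-equivariant deformation of $X$. Its fiber over $1$ is the normal affine surface $M=\operatorname{Spec}\cO(Z_0\setminus D_0)$. The vanishing also shows that a multiple of $A$ has no base points. As $A^2>0$ on $\bar Z$, the map $Z_0\setminus D_0\to M$ is proper and birational. By our hypothesis, it is the minimal resolution of $M$.

The $\C^*$-action identifies the part of a nearby fiber inside a Milnor ball with the complement in $M$ of a collar at infinity, see \cite[(2.2)]{Wa}. If $M$ is smooth, we are done. Otherwise its singular points are rational \cite{El}. Each of them has a smoothing, on its Artin component, whose Milnor fiber is diffeomorphic to the minimal resolution relative to the boundary \cite{Ar}. By openness of versality, these smoothings are realized simultaneously in the versal deformation of $X$. The resulting smooth fiber is a Milnor fiber of $X$ with the required diffeomorphism type.
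\end{proof}

\subsection{The identification of the fillings}

\begin{theorem}\label{types}
If $X$ is of one of the types (a)--(d), then every minimal filling $W$ of its link is diffeomorphic to a Milnor fiber of $X$.
\end{theorem}

\begin{proof}
Form $(Z,D)$ as in (\ref{ss:cap}), and take the marked ruling given by (\ref{height}) and (\ref{ss:marked}).

If its degree is $2$, we add a section to $H$, but not to $D$. Near each point of $\Sigma$ choose a holomorphic section disjoint from $H$. These extend to a smooth section disjoint from $H$ over the complement of one more small disc. Over that disc write $H=\{y=0\}\cup\{y=\infty\}$. After a homotopy the section extends across it as $y=t^k$, for some $k\in\Z$. Add the center of the disc to $\Sigma$.

By (\ref{realize}) and (\ref{count}), the marked ruling is now algebraic. All the blow-ups of $Z$ that we have made lie over $D$. Contract the corresponding curves in the complex model. We obtain a smooth projective rational surface $Z_0$ and a curve $D_0$ with graph $\Gamma^*$, such that the complement of a regular neighborhood of $D_0$ is diffeomorphic to $W$. The canonical classes of $Z$ and $Z_0$ correspond. Indeed, on the blown up surfaces the adjunction formula holds on both sides for the components of $H$ and of the fibers, and these span the rational homology.

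It remains to check the hypothesis of (\ref{pinkham}). A $(-1)$-curve disjoint from $D_0$ would give a smoothly embedded sphere $e\subset Z\setminus D$ with $e^2=K\cdot e=-1$. By \cite[Theorem A]{LL}, the class of such a sphere is represented by a symplectic $(-1)$-sphere. So it is effective for every tame $J$. Take $J$ equal to the complex structure on the cap and generic on $W$.

There is a positive combination $P$ of the components of $D$ which has positive degree on each of them. Since $P\cdot e=0$, all components of a cycle of class $e$ are disjoint from $D$ and have negative squares. By the maximum principle applied to $\varphi$, they lie in $W$. By genericity they are $(-1)$-spheres. This contradicts the minimality of $W$.
\end{proof}

\section{Final conclusions}\label{s:concl}
\numberwithin{equation}{section}

By Laufer's list, a taut weighted homogeneous singularity is either a cyclic quotient or of one of the types (a)--(d). The first case is covered by \cite{Li,NP} and the second by (\ref{types}). This proves Theorem (\ref{main}).

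A versal base has finitely many components, and every simple rational singularity is taut and weighted homogeneous \cite{St}. Hence:

\begin{corollary}
The minimal fillings of the link of a simple rational surface singularity are, up to diffeomorphism, exactly its Milnor fibers. In particular they are finite in number, and each of them is diffeomorphic to a Stein filling.
\end{corollary}

A rational triple point is Cohen--Macaulay of codimension two, so its versal base is smooth and coincides with the Artin component. This gives the analogue in multiplicity three of the uniqueness theorem of Ohta and Ono \cite{OO2}:

\begin{corollary}
Every minimal filling of the link of a rational triple point is diffeomorphic to its minimal resolution.
\end{corollary}

\begin{thebibliography}{00}

\bibitem{AO} Akhmedov, A., Ozbagci, B. \textit{Singularity links with exotic Stein fillings.} J. Singul. \textbf{8} (2014).

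\bibitem{Ar} Artin, M. \textit{Algebraic construction of Brieskorn's resolutions.} J. Algebra \textbf{29} (1974), 330--348.

\bibitem{BNP} Baykur, R.\.I., N\'emethi, A., Plamenevskaya, O. \textit{Stein fillings vs. Milnor fibers.} arXiv:2403.12216.

\bibitem{BPS} Beke, M., Plamenevskaya, O., Starkston, L. \textit{An unexpected rational blowdown.} arXiv:2510.00115.

\bibitem{BO} Bhupal, M., Ono, K. \textit{Symplectic fillings of links of quotient surface singularities.} Nagoya Math. J. \textbf{207} (2012).

\bibitem{BS} Bhupal, M., Stipsicz, A.I. \textit{Weighted homogeneous singularities and rational homology disk smoothings.} Amer. J. Math. \textbf{133} (2011).

\bibitem{CNP} Caubel, C., N\'emethi, A., Popescu-Pampu, P. \textit{Milnor open books and Milnor fillable contact 3-manifolds.} Topology \textbf{45} (2006), 673--689.

\bibitem{CP1} Choi, H., Park, J. \textit{On symplectic fillings of small Seifert 3-manifolds.} arXiv:1904.04955.

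\bibitem{CP2} Choi, H., Park, J. \textit{A topological characterization of symplectic fillings of Seifert 3-manifolds.} arXiv:2207.12663.

\bibitem{De} Degtyarev, A. \textit{Topology of algebraic curves. An approach via dessins d'enfants.} De Gruyter, 2012.

\bibitem{Ed} Edmonds, A.L. \textit{Deformation of maps to branched coverings in dimension two.} Ann. of Math. \textbf{110} (1979), 113--125.

\bibitem{El} Elkik, R. \textit{Singularit\'es rationnelles et d\'eformations.} Invent. Math. \textbf{47} (1978), 139--147.

\bibitem{La} Laufer, H.B. \textit{Taut two-dimensional singularities.} Math. Ann. \textbf{205} (1973), 131--164.

\bibitem{LL} Li, T.-J., Liu, A. \textit{Symplectic structure on ruled surfaces and a generalized adjunction formula.} Math. Res. Lett. \textbf{2} (1995), 453--471.

\bibitem{Li} Lisca, P. \textit{On symplectic fillings of lens spaces.} Trans. Amer. Math. Soc. \textbf{360} (2008), 765--799.

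\bibitem{Mc} McDuff, D. \textit{The structure of rational and ruled symplectic 4-manifolds.} J. Amer. Math. Soc. \textbf{3} (1990), 679--712.

\bibitem{NP} N\'emethi, A., Popescu-Pampu, P. \textit{On the Milnor fibers of cyclic quotient singularities.} Proc. London Math. Soc. \textbf{101} (2010). arXiv:0805.3449.

\bibitem{OO1} Ohta, H., Ono, K. \textit{Symplectic fillings of the link of simple elliptic singularities.} J. Reine Angew. Math. \textbf{565} (2003), 183--205.

\bibitem{OO2} Ohta, H., Ono, K. \textit{Simple singularities and symplectic fillings.} J. Differential Geom. \textbf{69} (2005), 1--42.

\bibitem{OO3} Ohta, H., Ono, K. \textit{Symplectic 4-manifolds containing singular rational curves with $(2,3)$-cusp.} S\'emin. Congr. \textbf{10}, Soc. Math. France, 2005, 233--241.

\bibitem{Or} Orevkov, S.Yu. \textit{Riemann existence theorem and construction of real algebraic curves.} Ann. Fac. Sci. Toulouse Math. \textbf{12} (2003), 517--531.

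\bibitem{Pa} Palka, K. \textit{Cuspidal curves, minimal models and Zaidenberg's finiteness conjecture.} J. Reine Angew. Math. \textbf{747} (2019).

\bibitem{PPSU} Park, H., Park, J., Shin, D., Urz\'ua, G. \textit{Milnor fibers and symplectic fillings of quotient surface singularities.} Adv. Math. \textbf{329} (2018).

\bibitem{P1} Pinkham, H. \textit{Normal surface singularities with $\C^*$ action.} Math. Ann. \textbf{227} (1977), 183--193.

\bibitem{P2} Pinkham, H. \textit{Deformations of normal surface singularities with $\C^*$ action.} Math. Ann. \textbf{232} (1978), 65--84.

\bibitem{PS} Plamenevskaya, O., Starkston, L. \textit{Unexpected Stein fillings, rational surface singularities and plane curve arrangements.} Geom. Topol. \textbf{27} (2023), 1083--1202.

\bibitem{Sta} Starkston, L. \textit{Symplectic fillings of Seifert fibered spaces.} Trans. Amer. Math. Soc. \textbf{367} (2015).

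\bibitem{St} Stevens, J. \textit{Simple surface singularities.} Algebr. Geom. \textbf{4} (2017). arXiv:1303.0692.

\bibitem{SSW} Stipsicz, A.I., Szab\'o, Z., Wahl, J. \textit{Rational blowdowns and smoothings of surface singularities.} J. Topol. \textbf{1} (2008), 477--517.

\bibitem{Wa} Wahl, J. \textit{Smoothings of normal surface singularities.} Topology \textbf{20} (1981), 219--246.

\bibitem{Zh} Zhang, W. \textit{The curve cone of almost complex 4-manifolds.} Proc. London Math. Soc. \textbf{115} (2017). arXiv:1501.06744.

\end{thebibliography}
\end{document}
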